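\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}

\title{Hitting time for Hamilton cycles under any constant spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Reveal the edges of an $(n,d,\lambda)$-graph in a uniformly random order. We show that for every $\eps>0$, if $\lambda\le(1-\eps)d$ and $d\ge d_0(\eps)$, then with high probability the edge that raises the minimum degree to $2$ also creates a Hamilton cycle. Chen, Chen, Im and Wang proved this when $d/\lambda$ exceeds a large absolute constant. Under our hypothesis even the Hamiltonicity of the base graph was a folklore conjecture, known for $d=\Omega(\log^3 n)$. We prove that conjecture, also for digraphs. The sharp threshold, and the hitting time for up to $c(\eps)\min\{d,\log n\}$ edge-disjoint Hamilton cycles, follow under the same hypothesis.
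\end{abstract}
\maketitle

\section{Introduction}
\subsection{Hitting time}
Order the edges of an $n$-vertex graph $G$ uniformly at random, and let $G_t$ be the spanning subgraph formed by the first $t$ of them. Write $\tau_j(G)$ for the first time at which $G_t$ has minimum degree at least $j$, and $\tau_{\HC}(G)$ for the first time at which it is Hamiltonian. Trivially $\tau_2\le\tau_{\HC}$. For $G=K_n$, Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} and Bollob\'as~\cite{Bol} showed that equality holds with high probability (whp), that is, with probability tending to $1$ as $n\to\infty$.

An \emph{$(n,d,\lambda)$-graph} is a $d$-regular graph on $n$ vertices whose adjacency eigenvalues, apart from the largest one, lie in $[-\lambda,\lambda]$. Frieze and Krivelevich~\cite{FK} obtained the same equality for these graphs when $\lambda=o(d^{5/2}/(n\log n)^{3/2})$, and asked how far the spectral condition can be weakened. Alon and Krivelevich~\cite{AK} weakened it for dense graphs. Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS} then proved that $G$ itself is Hamiltonian once $d/\lambda$ is a large constant, and their methods led to the following theorem.

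\begin{theorem}[Chen, Chen, Im and Wang~\cite{CCIW}]\label{thm:old}
For some absolute constant $C$, every $(n,d,\lambda)$-graph with $\lambda\le d/C$ satisfies $\tau_2=\tau_{\HC}$ whp.
\end{theorem}

The proofs in~\cite{DMMPS,CCIW} use P\'osa rotations and need small sets to expand by a large factor. If we only know that $\lambda\le(1-\eps)d$, this factor can be close to $1$. A folklore conjecture, recorded in~\cite{Muy}, asserts that $G$ is nevertheless Hamiltonian when $d$ is large in terms of $\eps$. Brada\v c and Janzer~\cite{BJ} proved Hamiltonicity for $d\ge(\eps^{-1}\log n)^{10^9}$, and M\"uyesser~\cite{Muy} for $d\ge C\eps^{-6}\log^3n$. Both bounds are far above the degrees of $G_{\tau_2}$, which are $O(\log n)$. Our main result is that any constant gap suffices for the hitting time.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$ there is $d_0$ such that every $(n,d,\lambda)$-graph $G$ with $d\ge d_0$ and $\lambda\le(1-\eps)d$ satisfies $\tau_2(G)=\tau_{\HC}(G)$ whp.
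\end{theorem}

Since $\lambda\ge1$, the hypothesis of Theorem~\ref{thm:old} forces $d\ge C$. Thus Theorem~\ref{thm:main} contains Theorem~\ref{thm:old}, and for large $d$ it replaces $C$ by any constant greater than $1$. The proof also settles the conjecture.

\begin{corollary}\label{cor:folklore}
For every $\eps\in(0,1)$ there is $d_0$ such that every $(n,d,\lambda)$-graph with $d\ge d_0$ and $\lambda\le(1-\eps)d$ is Hamiltonian.
\end{corollary}

\subsection{Sharp thresholds}
Let $G_p$ be obtained by keeping each edge of $G$ independently with probability $p$. For $\lambda\le d/C$, the threshold for Hamiltonicity of $G_p$ was found in~\cite{CCIW}. For a small gap, the robust results of~\cite{BJ} apply when $pd$ is a large power of $\log n$. We can now locate the threshold for every constant gap.

\begin{corollary}\label{cor:threshold}
Let $G$ be as in Theorem~\ref{thm:main} and put $\mu=n\big((1-p)^d+dp(1-p)^{d-1}\big)$. Then whp $G_p$ is Hamiltonian if $\mu\to0$, and whp it is not if $\mu\to\infty$. In particular, $\log n/d$ is a sharp threshold when $d=\omega(\log n)$.
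\end{corollary}

\subsection{$k$ edge-disjoint Hamilton cycles}
Let $\tau_{k\HC}$ be the first time at which $G_t$ has $k$ edge-disjoint Hamilton cycles. The next theorem was proved in~\cite{CCIW} for $\lambda\le d/C$.

\begin{theorem}\label{thm:k}
For every $\eps\in(0,1)$ there are $d_0,c>0$ with the following property. If $G$ is an $(n,d,\lambda)$-graph with $d\ge d_0$ and $\lambda\le(1-\eps)d$, then whp $\tau_{2k}(G)=\tau_{k\HC}(G)$ for all $1\le k\le c\min\{d,\log n\}$.
\end{theorem}

\subsection{Robust Hamiltonicity of spectral expanders}
These results rest on one deterministic theorem. Here $\|\cdot\|$ is the Euclidean operator norm, and $J$ is the square matrix, of the order $m$ given by the context, with all entries $1/m$.

\begin{theorem}\label{thm:robust}
For every $\eps\in(0,1)$ there is $\alpha>0$ such that the following holds. Let $P$ be an $n\times n$ matrix with entries in $[0,\alpha]$, with all row and column sums $1\pm\eps^2/1000$, and with $\|P-J\|\le1-\eps$. Then the digraph with arcs $\{ij:i\ne j,\ P_{ij}>0\}$ has a directed Hamilton cycle.
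\end{theorem}

Corollary~\ref{cor:folklore} is the case where $P$ is the adjacency matrix divided by $d$. To deduce Theorem~\ref{thm:main} we follow~\cite{CCIW} in placing each exceptional vertex on a path of length two. As $P$ need not be symmetric, these paths can simply be contracted.

To prove Theorem~\ref{thm:robust}, we split the vertices into boundedly many layers and join consecutive layers by perfect matchings. Between some layers we plant long alternating cycles, called switches. A switch has two states, and every choice of states gives a cycle factor. Each switch also has a marked arc, and a small gadget can merge all cycles that contain marked arcs. With random states, a cycle of the factor is a random walk until it meets some switch twice. The local lemma therefore gives a factor with no unmarked cycle, provided that quick returns to a switch are impossible. We exclude quick returns by choosing two of the matchings carefully. That choice needs strong expansion, which we create by inserting long random paths between the two matchings.

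Several ingredients come from earlier work. Random layers joined by matchings are used in~\cite{FHMV,Muy}. The gadget is a Hamilton router of Bowtell, Montgomery, M\"uyesser and Pokrovskiy, with comparators built from even cycles as in~\cite{HMMP,Muy}. Our sampling lemma adapts the method of Bilu and Linial~\cite{BL}, and our connecting lemma that of Broder, Frieze and Upfal~\cite{BFU}. Kun~\cite{Kun} used the local lemma to find subgraphs of large girth in expanders.

\subsection{Paper organization}
Section~\ref{sec:prelim} collects tools. Section~\ref{sec:hitting} derives Theorem~\ref{thm:main} from Theorem~\ref{thm:robust}, which is proved in Section~\ref{sec:robust}. Sections~\ref{sec:k} and~\ref{sec:threshold} give Theorem~\ref{thm:k} and Corollary~\ref{cor:threshold}, and Section~\ref{sec:remarks} discusses open problems.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
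The adjacency matrix of $G$ is $A(G)$. For a matrix $M$, we write $M[X,Y]$ for the submatrix with rows $X$ and columns $Y$, and $M(X,Y)$ for the sum of its entries. The indicator vector of $X$ is $\one_X$, and $D_X$ is the corresponding diagonal matrix. Unlabelled vector norms are Euclidean, $\preceq$ is the semidefinite order, and $\log$ is the natural logarithm. We use the inequalities of Chernoff and Bernstein freely. We also use the fact that $\|M\|\le a$ if all absolute row and column sums of $M$ are at most $a$.

\subsection{The local lemma}
\begin{lemma}\label{lem:lll}
Consider finitely many independent random variables with finite ranges, and finitely many events $A$, each with a nonempty \emph{support} $s(A)$ in some ground set. Assume one of the following.
\begin{itemize}
\item[(i)] The ground set indexes the variables, and each $A$ is determined by those in $s(A)$.
\item[(ii)] Each event says that certain variables take prescribed values, and events with disjoint supports never prescribe different values to the same variable.
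\end{itemize}
If $0<\kappa\le1/2$ and $\sum_{A:\,v\in s(A)}\Pr(A)e^{2\kappa|s(A)|}\le\kappa$ for every $v$, then some outcome avoids all the events.
\end{lemma}
\begin{proof}
Put $x_A=\Pr(A)e^{2\kappa|s(A)|}\le1/2$. The product of $1-x_B$ over all $B$ whose support meets $s(A)$ is at least $e^{-2\kappa|s(A)|}$. In case (i), apply the usual local lemma. In case (ii), resetting the variables of $A$ to their prescribed values destroys no event with support disjoint from $s(A)$, so the lopsided local lemma~\cite{ES} applies.
\end{proof}

\subsection{Matrix inequalities}
\begin{lemma}[Kyng, Luh and Song~\cite{KLS}]\label{lem:kls}
Let $\xi_i$ be finitely many independent real random variables with finite supports, let $u_i$ be real vectors, and put $\sigma^2=\|\sum_i\operatorname{Var}(\xi_i)(u_iu_i^T)^2\|$. Then $\|\sum_i(\xi_i-\E\xi_i)u_iu_i^T\|\le4\sigma$ with positive probability.
\end{lemma}

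The next lemma is~\cite[Lemma 3.3]{BL}, applied to $\left(\begin{smallmatrix}0&M\\M^T&0\end{smallmatrix}\right)$.
\begin{lemma}[Bilu and Linial]\label{lem:bl}
Let $0<a\le1/2$. If $M$ has absolute row and column sums at most $3$, and $|M(S,T)|\le a\sqrt{|S||T|}$ for all $S,T$, then $\|M\|=O(a\log(1/a))$.
\end{lemma}

\begin{lemma}[{Bandeira and van Handel~\cite[Corollary 3.12 and Remark 3.13]{BvH}}]\label{lem:bvh}
Let $M$ be a symmetric $n\times n$ matrix whose entries on and above the diagonal are independent, have mean zero and lie in $[-1,1]$. If $\sum_j\E M_{ij}^2\le\sigma^2$ for all $i$, then whp $\|M\|=O(\sigma+\sqrt{\log n})$.
\end{lemma}

\subsection{Estimates}
We use two elementary estimates.
\begin{itemize}
\item[(E1)] Let $w$ be a nonnegative square matrix with row sums at most $a$. The sum of $\prod w(\text{parent},\text{child})$ over all $t$-vertex trees with a given root is at most $t^{t-2}a^{t-1}/(t-1)!\le(ea)^{t-1}$, by Cayley's formula.
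\item[(E2)] If $M$ has order $m$, then $\|Mf\|\le\|M-J\|\,\|f\|+\|f\|_1/\sqrt m$ for every vector $f$.
\end{itemize}

\section{Hitting time properties}\label{sec:hitting}
Let $G$ be as in Theorem~\ref{thm:main}, with $n$ large. Give its edges independent uniform labels in $[0,1]$. Ordering the edges by label generates the process, and the edges with label at most $p$ form $G_p$. In this section we define $p,p',\bar d,\beta$ by
\[
(1-p)^d=\frac{\log n}{n},\qquad p'=\min\{1,100p\},\qquad \bar d=dp,\qquad \beta=\eps^2/10^5 .
\]
Then $\frac13\min\{d,\log n\}\le\bar d\le\log n$. Let $X$ be the set of vertices whose degree in $G_p$ is not $(1\pm\beta)\bar d$.

\subsection{Exceptional vertices}
\begin{lemma}\label{lem:properties}
There are $m\in\mathbb N$ and $\zeta\in(0,\beta/2)$, depending only on $\eps$, such that if $d_0$ is large then whp:
\begin{itemize}
\item[(P1)] $\delta(G_p)=0$ and $\delta(G_{p'})\ge\bar d$;
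\item[(P2)] $|X|=o(n)$, and every ball of radius $2$ in $G_{p'}$ contains fewer than $m$ vertices of $X$;
\item[(P3)] if $\deg_{G_p}(v)\le\zeta\bar d$, then no other vertex of $X$ is within distance $2$ of $v$ in $G_{p'}$;
\item[(P4)] deleting the rows and columns in $X$ from $A(G_p)-pA(G)$ leaves a matrix of norm at most $2\beta\bar d$.
\end{itemize}
\end{lemma}
\begin{proof}
The number of isolated vertices of $G_p$ has mean $\log n$ and variance at most $\log n+ndp(1-p)^{2d-1}=\log n+o(1)$, so it is positive whp. The second part of (P1) is trivial if $p'=1$. Otherwise $d\ge\log n$, and a vertex violates it with probability at most $e^{-100\bar d/8}=o(1/n)$.

Call $G$ \emph{sparse} if $d<\beta\log n/10$, in which case $1-p\le\beta/10$, and \emph{dense} otherwise. For $\xi\sim\mathrm{Bin}(d,p)$, $a=\beta^3/400$ and small enough $\zeta$, we claim that
\begin{equation}\label{eq:tails}
\Pr(|\xi-\bar d|>\beta\bar d/2)\le n^{-a},\qquad \Pr(\xi\le2\zeta\bar d)\le n^{-1+a/2}.
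\end{equation}
In the dense case the first bound is Chernoff's. In the sparse case the deviation forces $d-\xi\ge\beta d/4$, which has probability at most $2^d(1-p)^{\beta d/4}\le n^{-a}$. For the second bound put $t=2\zeta\bar d$. The probability is at most
\[
(1-p)^{d-t}\sum_{i\le t}\bar d^{\,i}/i!\le(\log n/n)^{1-2\zeta}\big(e/(2\zeta)\big)^{2\zeta\log n},
\]
which proves~\eqref{eq:tails}. Markov's inequality now gives $|X|=o(n)$ whp.

Let $m=\lceil2/a\rceil$, and fix a tree in $G$ with at most $2m+1$ vertices. For each of its vertices separately, recompute the degree in $G_p$ using fresh labels on the edges to the other vertices of the tree. The results are independent copies of $\xi$, are independent of the labels of the tree, and differ from the true degrees by at most $2m\le\zeta\bar d$. By (E1), the expected number of such trees in $G_{p'}$ is $n^{1+o(1)}$. So the second part of (P2) fails with probability at most $n^{1-am+o(1)}$, and (P3) fails with probability at most $n^{-a/2+o(1)}$.

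In the dense case $\bar d\ge\beta\log n/30$, so (P4) follows from Lemma~\ref{lem:bvh}. In the sparse case the absolute row sums outside $X$ are at most $2(1-p)d+\beta\bar d\le2\beta\bar d$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\begin{lemma}\label{lem:sandwich}
Assume \textup{(P2)--(P4)}, and that $d_0$ is large. Then every spanning subgraph $H\subseteq G_{p'}$ with $\delta(H)\ge2$ and $\Delta(G_p\setminus H)\le\zeta\bar d/2$ is Hamiltonian.
\end{lemma}
\begin{proof}
Greedily choose for each $x\in X$ two $H$-neighbours $u_x,w_x\notin X$, with all chosen vertices distinct. If $\deg_{G_p}(x)\le\zeta\bar d$, then by (P3) any two neighbours will do. Otherwise $\deg_H(x)\ge\zeta\bar d/2\ge3m+2$, and by (P2) at most $3m$ neighbours are unavailable.

The paths $u_xxw_x$ and the remaining single vertices partition $V(G)$ into $n'=(1-o(1))n$ paths. Index a matrix $P$ by these paths. Put $P_{ij}=1/\bar d$ if the last vertex of path $i$ is adjacent in $H\cap G_p$ to the first vertex of path $j$, and $P_{ij}=0$ otherwise. By (P2), all row and column sums are $1\pm(\beta+\zeta/2+3m/\bar d)$, and hence $1\pm2\beta$. By (P4), $P$ differs in norm by at most $2\beta+\zeta/2$ from the corresponding submatrix of $A(G)/d$. Therefore
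\[
\|P-J\|\le\lambda/d+2\beta+\zeta/2+(1-n'/n)\le1-\eps/2 .
\]
Theorem~\ref{thm:robust}, applied with $\eps/2$, joins the paths into a Hamilton cycle of $H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By (P1), whp $G_p\subseteq G_{\tau_2}\subseteq G_{p'}$. Apply Lemma~\ref{lem:sandwich} to $H=G_{\tau_2}$.
\end{proof}

\section{Robust Hamiltonicity of spectral expanders}\label{sec:robust}
\subsection{Reduction to bounded degree}
A bipartite graph with parts of equal size and biadjacency matrix $A$ is \emph{$r$-good} if all its degrees are $(1\pm\eps^2/400)r$ and $\|A/r-J\|\le1-\eps/2$.

\begin{lemma}\label{lem:good}
Let $r\ge100/\eps$, and consider an $r$-good graph with parts $X,Y$.
\begin{itemize}
\item[(a)] If $S\subseteq X$, $T\subseteq Y$ and $|T|\le|S|\le2|X|/3$, then $e(S,Y\setminus T)\ge\eps r|S|/10$.
\item[(b)] For $r'=\lfloor(1-\eps/20)r\rfloor$ there is an $r'$-regular spanning subgraph whose biadjacency matrix $A'$ satisfies $\|A'/r'-J\|\le1-\eps/4$. In particular, there is a perfect matching.
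\end{itemize}
\end{lemma}
\begin{proof}
Write $M=A/r$ and $a=\eps^2/400$. For (a), we may assume $|T|=|S|=x|X|$. The vectors $f=\one_S-x\one$ and $g=\one_T-x\one$ have sum zero, so
\[
M(S,T)-(x+3a)|S|\le f^TMg\le(1-\eps/2)(1-x)|S|.
\]
As $M(S,Y)\ge(1-a)|S|$ and $x\le2/3$, this gives $M(S,Y\setminus T)\ge(\eps/6-4a)|S|\ge\eps|S|/10$.

By max-flow min-cut, an $r'$-factor exists if $M(S,Y\setminus T)\ge(1-\eps/20)(|S|-|T|)$ whenever $|S|>|T|$. Exchanging the parts and replacing $(S,T)$ by $(Y\setminus T,X\setminus S)$ if necessary, we may assume $|S|+|T|\le|X|$. If $|S|-|T|\ge\eps|S|/10$, the condition follows from $M(S,Y\setminus T)\ge|S|-|T|-2a|S|$. Otherwise $|S|\le2|X|/3$, and it follows from (a). Finally, $A'/r'-M$ has absolute row and column sums at most $2(1-r'/r)+a\le\eps/4$.
\end{proof}

Our digraphs have no loops or repeated arcs. A digraph is $d$-regular if all in- and out-degrees equal $d$.

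\begin{proposition}\label{prop:digraph}
Let $\eps\in(0,1)$, let $d$ be sufficiently large in terms of $\eps$, and let $n$ be sufficiently large in terms of both. Then every $d$-regular digraph $G$ on $n$ vertices with $\|A(G)/d-J\|\le1-\eps$ has a directed Hamilton cycle.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:robust}, assuming Proposition~\ref{prop:digraph}]
Choose $r$ large in terms of $\eps$, and then $\alpha$ small in terms of $r$. For each arc $ij$, let $u_{ij}=\one_{\{i,n+j\}}\in\mathbb R^{2n}$, and independently let $\xi_{ij}$ be $1/r$ with probability $rP_{ij}$ and $0$ otherwise. In Lemma~\ref{lem:kls} we have $\sigma^2\le\frac2r\|\sum P_{ij}u_{ij}u_{ij}^T\|\le8/r$. Take the outcome it provides, and let $A$ be the $0/1$ matrix of the arcs with $\xi_{ij}\ne0$. The diagonal entries show that the row and column sums of $A/r$ are within $12/\sqrt r+\alpha$ of those of $P$. The off-diagonal block shows that $\|A/r-P\|\le12/\sqrt r+\alpha$. So $A$ defines an $r$-good graph. Lemma~\ref{lem:good}(b) gives an $r'$-regular spanning subdigraph, and since $n\ge1/(2\alpha)$, the proposition applies to it with $\eps/4$.
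\end{proof}

From now on $G$ is as in Proposition~\ref{prop:digraph}. Put $V=V(G)$, $P=A(G)/d$ and $E=P-J$, so that $E=P(\Id-J)=(\Id-J)P$ and $P^j=J+E^j$. Choose integers
\[
1/\eps\ll C\ll1/\eta\ll b\ll K\ll s\ll h\ll L\ll q\ll d\ll n,
\]
each from $C$ onwards sufficiently large in terms of those before it, and set
\[
\gamma=q^{-1/2},\qquad \ell=\lceil(\log n)^{1/10}\rceil .
\]
For the rest of the section, constants in $O(\cdot)$ may depend on $\eps,\dots,q$ but not on $d$ or $n$. A term $o(1)$ tends to $0$ as $d\to\infty$, with $n$ large in terms of $d$. Distances are measured in $G$ with directions ignored, so a ball of radius $t$ has at most $2(2d)^t$ vertices.

\subsection{Cells and segments}
Since $d$ is bounded, random choices cannot be controlled by a union bound over the vertices. We use the following lemma instead.

Let the vertices carry independent random variables with finite ranges. A \emph{family} is a set of items $i$. Each item has two vertices $x_i,y_i$ at distance at most $L$, and an indicator $\xi_i$ determined by the variables within distance $L$ of $x_i$. We require that the indicators of one family are mutually independent, and that the expectation of $\Xi=\sum_i\xi_i\one_{x_i}\one_{y_i}^T$ has row and column sums at most $1$. A \emph{local event} at $v$ is an event of probability at most $\exp(-d^{1/20})$ determined by the variables within distance $3L$ of $v$.

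\begin{lemma}\label{lem:sampling}
Given $O(1)$ families, and $O(1)$ local events at each vertex, some outcome avoids all the local events and has the following property. For every family and all $A,B\in\{P,P^T\}$, the matrix $Y=\Xi-\E\Xi$ satisfies
\[
\|AY\one\|_\infty=o(1),\qquad\|AY^T\one\|_\infty=o(1),\qquad\|AYB\|=o(1).
\]
\end{lemma}
\begin{proof}
By Chernoff's bound we may add, as further local events, that a given row or column sum of $\Xi$ exceeds $d^{1/10}$, and that a given entry of $AY\one$ or $AY^T\one$ exceeds $d^{-1/4}$ in absolute value. If these are avoided, then $\|Y\|\le2d^{1/10}$, and $AYB$ has absolute row and column sums at most $3$.

Put $\theta=d^{-1/2}$. For $S',T'\subseteq V$ define, entrywise, $f_{S'}=\min\{1,A^T\one_{S'}/\theta\}$ and $g_{T'}=\min\{1,B\one_{T'}/\theta\}$. Let $m'=|S'|+|T'|$. Then $f_{S'}^TYg_{T'}$ is a sum of independent centred terms bounded by $1$, with variance at most $\|f_{S'}\|_1\le m'\sqrt d$. By Bernstein's inequality,
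\begin{equation}\label{eq:fingerprint}
|f_{S'}^TYg_{T'}|\le d^{3/8}(|S'|+|T'|)
\end{equation}
fails with probability at most $2\exp(-m'd^{1/4}/3)$.

Join two vertices if their distance is at most $L+2$. Whenever $S'\cup T'$ is connected in this graph, forbid the failure of~\eqref{eq:fingerprint}, with support the set of vertices within distance $3L$ of $S'\cup T'$. By (E1), each vertex lies in $d^{O(m')}$ supports with a given $m'$. So Lemma~\ref{lem:lll}(i), with $\kappa=d^{-4L}$, lets us avoid these events and all local events. Both $f_{S'}^TYg_{T'}$ and $m'$ are additive over the components of $S'\cup T'$. Hence~\eqref{eq:fingerprint} now holds for all $S',T'$.

Take any $S,T\subseteq V$, and put $f=A^T\one_S$, $g=B\one_T$ and $m=|S|+|T|$. Let $S'\subseteq S$ and $T'\subseteq T$ keep each element independently with probability $\theta$. Since $0\le f\le1$, truncation at $1$ only helps, and $\E\|f-f_{S'}\|^2\le|S|/(\theta d)=\theta|S|$. The same holds for $g$. So we can fix $S',T'$ with
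\[
|S'|+|T'|+\|f-f_{S'}\|^2+\|g-g_{T'}\|^2\le2\theta m .
\]
As $\|f\|,\|g\|\le\sqrt m$, we get $|f^TYg|\le2\theta md^{3/8}+3\sqrt{2\theta}\,m\|Y\|\le3d^{-1/8}m$. The row and column sums also give $|f^TYg|\le3\min\{|S|,|T|\}$. The geometric mean of these two bounds is at most $5d^{-1/16}\sqrt{|S||T|}$, and Lemma~\ref{lem:bl} finishes the proof.
\end{proof}

Call a set $W$ \emph{$w$-thin} if $AD_WA^T\preceq wAA^T+o(1)\Id$ for $A\in\{P,P^T\}$. This property passes to subsets. Multiplying on both sides by $\Id-J$ gives the same inequalities for $A\in\{E,E^T\}$. Thus $\|D_WEM\|^2\le w\|EM\|^2+o(1)$ whenever $\|M\|\le1$, and $\|ED_W\|^2\le w\|E\|^2+o(1)$. So if $W$ is $w$-thin, $W'$ is $w'$-thin and $j\ge1$, then
\begin{equation}\label{eq:thin}
\|E^j[W,W']\|\le\sqrt{ww'}\,(1-\eps)^j+o(1).
\end{equation}

Let each vertex choose one of $qs^2$ \emph{cells} uniformly at random. Apply Lemma~\ref{lem:sampling} with one family $\Xi=D_W$ for each cell $W$, and fix the resulting partition. It has the following property.
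\begin{itemize}
\item[(C)] If $W$ is the union of a $w$-fraction of the cells, then $W$ is $w$-thin, and every vertex has $(w+o(1))d$ in-neighbours and $(w+o(1))d$ out-neighbours in $W$. Hence $|W|=(w+o(1))n$.
\end{itemize}
Group the cells into \emph{layers} $V_1,\dots,V_q$ of $s^2$ cells each. We next choose the paths that will amplify the spectral gap.

\begin{lemma}\label{lem:segments}
There are $N$ disjoint directed paths of length $L$, called \emph{segments}, with the following properties. Let $S_0$ and $S_1$ be the sets of their first and last vertices, and let $\Sigma$ be the $n\times n$ matrix with a $1$ at $(x,y)$ if a segment runs from $x$ to $y$, and zeros elsewhere.
\begin{itemize}
\item[(S1)] The sets $S_0,S_1$ are $(1/q)$-thin. For every $v$, the numbers $P(v,S_0)$, $P(S_1,v)$ and $N/n$ lie between $(1-5\gamma)/q$ and $(1-2\gamma)/q$.
\item[(S2)] In each cell, at most $\gamma d/(qs^2)$ out-neighbours of any vertex lie on segments, and likewise for in-neighbours. Hence at most $\gamma n/(qs^2)$ vertices of the cell lie on segments.
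\item[(S3)] $\|(q^2P\Sigma P-qJ)[V_q,V_1]\|\le(1-\eps)^L+5\gamma$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\rho=(1-3\gamma)/q$, and select each directed walk of length $L$ independently with probability $\rho d^{-L}$. The variable at $v$ records the selected walks that start at $v$. We use three families with the walks as items, taking $(x_i,y_i)$ to be (start, end), (start, start) and (end, end). The matrix $\Xi$ of the first has mean $\rho P^L$, and the other two have mean $\rho\,\Id$.

Call a selected walk \emph{spoilt} if it repeats a vertex or meets another selected walk. Fix $v$, and let $\mathcal W$ be the set of walks starting at an out-neighbour of $v$. Their probabilities sum to $\rho d$, and those that repeat a vertex contribute $O(1)$. Let $Z$ count the selected walks in $\mathcal W$ that meet another selected walk. In the intersection graph of the selected walks, they are covered by disjoint trees, each with a root in $\mathcal W$ and at least two vertices. The walks meeting a given walk have total probability at most $a=(L+1)^2\rho$, which is much smaller than $\gamma$. Summing over all possible forests and using (E1), we obtain
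\[
\E e^Z\le\exp\Big(\rho d\sum_{t\ge2}e^t(ea)^{t-1}\Big)\le e^{\gamma\rho d/4}.
\]
So having more than $\gamma\rho d$ spoilt walks in $\mathcal W$ is a local event. The same holds for walks ending at an in-neighbour of $v$. Next, the number of incidences between selected walks and the out-neighbours (or in-neighbours) of $v$ in a cell is a sum of independent terms in $[0,L+1]$, with mean at most $2(L+1)\rho d/(qs^2)$. That it exceeds $\gamma d/(qs^2)$ is again a local event.

Apply Lemma~\ref{lem:sampling}, and let the segments be the selected walks that are not spoilt. Then (S2) holds. The last two families dominate $D_{S_0}$ and $D_{S_1}$, so both sets are $\rho$-thin. Also $P(v,S_0)$ and $P(S_1,v)$ lie between $(1-\gamma)\rho-o(1)$ and $\rho+o(1)$, and they average to $N/n$. This gives (S1). Finally, up to an error of norm $o(1)$,
\[
q^2P\Sigma P-qJ=q^2\rho E^{L+2}-3\gamma qJ-q^2P(\Xi-\Sigma)P .
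\]
Restrict to $V_q\times V_1$. The first term has norm at most $(1-\eps)^L+o(1)$ by~\eqref{eq:thin}, and the second has norm $3\gamma+o(1)$. The third counts spoilt walks, so its absolute row and column sums are at most $\gamma+o(1)$.
\end{proof}

Fix the segments, and call the vertices outside them \emph{free}. A set of free vertices of a layer is \emph{full} if it contains all free vertices of that layer outside some $3s$ cells. We record a consequence.
\begin{itemize}
\item[(G)] Let $|X|=|Y|$, where $X$ is full or equals $S_1$, and $Y$ is full or equals $S_0$. Then the arcs from $X$ to $Y$ form a $(d/q)$-good graph. If $U$ is the set of free vertices of a cell, then $A(G)[U,U]$ defines a $d/(qs^2)$-good graph.
\end{itemize}
Indeed, in the first case the degrees are $(1\pm4/s)d/q$ by (C), (S1) and (S2), and~\eqref{eq:thin} gives
\[
\|qP[X,Y]-J\|\le q\|E[X,Y]\|+\big|q|X|/n-1\big|\le1-\eps+5/s .
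\]
The second case is the same, with $qs^2$ in place of $q$.

\subsection{Spread cycles and connecting paths}
An \emph{alternating cycle} consists of distinct \emph{tails} $x_1,\dots,x_m$ and \emph{heads} $y_1,\dots,y_m$, where $m\ge2$, and the arcs $x_iy_i$ and $x_iy_{i+1}$, with indices modulo $m$. Its two perfect matchings are its \emph{states}. A vertex set is \emph{$r$-spread} if every ball of radius $t\le r$ contains $O((t+1)\log d)$ of its vertices.

Let $W_0$ be a cell and let $W_1,W_2$ be unions of $s$ cells each, all three sets disjoint. A \emph{track} is a sequence $v_0\dots v_{4K}$ with both ends in $W_0$, the other even-indexed vertices in $W_1$, and the odd-indexed vertices in $W_2$, such that $v_{i-1}v_i$ and $v_{i+1}v_i$ are arcs for every odd $i$. We view a track as an edge joining its ends.

\begin{lemma}\label{lem:cycles}
There is a graph $H$ on $W_0$ whose edges are internally disjoint tracks, each made of distinct free vertices, with the following property. Suppose that $Z\subseteq W_0$, $|Z|\ge\eta|W_0|/10$, $F\subseteq V$, $|F|\le n/\log n$ and $1\le k\le2^{\ell^2}$. Then $H[Z]$ has a cycle of length between $k$ and $k+3\log n$ whose tracks avoid $F$ and form an $\ell^5$-spread alternating cycle.
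\end{lemma}
\begin{proof}
Put $w=1/(qs^2)$ and $n_0=|W_0|$. Select each track independently with probability $b(wd)^{-1}(swd)^{1-4K}$, and let $b\Pi(u,v)$ be the expected number of selected tracks from $u$ to $v$. The matrix $\Pi$ is symmetric, with entries $O(1/d)$ and row sums $1+o(1)$. It is a product of $4K$ factors, each of the form $(w'w'')^{-1/2}P[W',W'']$ or its transpose, where $w',w''$ are the fractions of the cells in $W',W''$. By (C) and~\eqref{eq:thin}, each factor is a constant matrix of norm $1$ plus a remainder of norm at most $1-\eps+o(1)$. The remainder and its transpose send constant unit vectors to vectors of norm $o(1)$. Hence $\|\Pi-J\|\le(1-\eps)^{4K}+o(1)\le b^{-2}$. Starting from $\|\Pi\one_v\|=O(d^{-1/2})$ and iterating (E2), we get
\begin{equation}\label{eq:Pi}
\Pi^j(u,v)\le O(d^{-1/2})b^{-2j}+2^j/\sqrt{n_0}\qquad(j\ge1).
\end{equation}

Let $g=\lfloor\log n/(10\log(4eb))\rfloor$. Whenever $1\le j\le2g$ distinct selected tracks form a walk whose ends are at distance at most $j/\log(2d)$ in $G$, delete one of them. By~\eqref{eq:Pi}, the expected number of these deletions is at most
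\[
n_0\sum_{j=1}^{2g}2e^j(2b)^j\big(O(d^{-1/2})b^{-2j}+2^j/\sqrt{n_0}\big)=o(n_0).
\]
Also delete the tracks that repeat a vertex, contain a segment vertex, or share an inner vertex with another selected track. The tracks with a given vertex in a given position have total probability at most $2b$ for an end position, and at most $2b/s$ for an inner one. So the expected number of further deletions is at most $(O(1/d)+20Kb\gamma+64K^2b^2/s)n_0$. Altogether, with probability at least $1/2$ we delete at most $n_0$ tracks.

Let $m=\lceil\eta n_0/100\rceil$. For disjoint $m$-sets $X,Y\subseteq W_0$ we have $b\Pi(X,Y)\ge b(m^2/n_0-m/b^2)\ge100n_0$. By Chernoff's bound, with probability at least $1-4^{n_0}e^{-12n_0}$ every such pair is joined by at least $50n_0$ selected tracks. Fix an outcome with both properties, and let $H$ consist of the surviving tracks. It has girth greater than $2g$.

Given $Z,F,k$, let $H'$ be obtained from $H[Z\setminus F]$ by deleting the at most $|F|$ tracks that meet $F$. Then $H'$ has at least $9m$ vertices, and any two disjoint $m$-sets in it are joined by at least $10n_0$ edges.

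Fix a set $Z_1$ of $5m$ vertices of $H'$. We claim that some ball $Z_2$ of radius at most $\log_2n$ in $H'[Z_1]$ has at least $m$ vertices. Suppose not. In what remains of $H'[Z_1]$, repeatedly remove a ball of radius at most $\log_2n$ whose size at most doubles when the radius grows by one. Stop once between $m$ and $2m$ vertices have been removed. They have at most $2m$ further neighbours in $Z_1$, so at least $m$ vertices have no edge to them, a contradiction.

At least $2m$ vertices of $H'-Z_1$ have a neighbour in $Z_2$. They span at least $10n_0$ edges, and hence a subgraph of minimum degree at least $3$. Take a random non-backtracking walk $z_0\dots z_k$ in this subgraph. By the girth condition, given $z_0,\dots,z_{j-g}$, each value of $z_j$ has probability at most $2^{-g}$. Since $2k^2(2d)^{3\ell^5}2^{-g}<1$, there is such a walk in which $z_i$ and $z_j$ are at distance more than $3\ell^5$ in $G$ whenever $j-i\ge g$. This walk is a path. Close it into a cycle through $Z_2$, using at most $2+2\log_2n\le3\log n$ edges.

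It remains to check that the cycle is spread. Consider a ball of $G$ with radius $t+2K$, where $t\le\ell^5$. If it contains $z_i$ and $z_j$, then $|i-j|<g$, so the first round of deletions gives $|i-j|\le(2t+4K)\log(2d)$. The closing path splits into $O(1)$ paths of length at most $g$, and the same bound holds on each. Every vertex of a track is within distance $2K$ of an end. So the concentric ball of radius $t$ contains $O((t+1)\log d)$ vertices of the alternating cycle.
\end{proof}

\begin{lemma}\label{lem:connect}
Let $U$ be the set of free vertices of a cell. Let $a_1,a_1',a_2,a_2',\dots$ be distinct vertices outside $U$ that form an $\ell$-spread set. Then there are disjoint directed paths from $a_i$ to $a_i'$, for all $i$, with inner vertices in $U$ and at most $3\log^2n$ vertices each.
\end{lemma}
\begin{proof}
By (G) and Lemma~\ref{lem:good}(b), the arcs inside $U$ support a doubly stochastic matrix $P_0$ with entries $O(1/d)$ and $\|P_0-J\|\le\nu:=1-\eps/4$. Let $\mu_i$ be the uniform distribution on the out-neighbours of $a_i$ in $U$, and $\mu_i'$ that on the in-neighbours of $a_i'$ in $U$. These vectors have norm $O(d^{-1/2})$. Put $\mu=\sum_i(\mu_i+\mu_i')$.

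Let $M$ be a product of $t\ge0$ factors, each $P_0$ or $P_0^T$. If $t<\ell$, then an entry of $M\mu$ receives contributions from $O((t+1)\log d)$ of the distributions. Each contribution is at most $O(d^{-1/2})\nu^t+1/|U|=O(d^{-1/2})\nu^t$. Further factors do not increase the largest entry. So for every $t$,
\begin{equation}\label{eq:load}
\|M\mu\|_\infty\le\phi(t):=O(d^{-1/2}\log d)\,(u+1)\nu^u,\qquad\text{where }u=\min\{t,\ell-1\}.
\end{equation}

Let $t_0=\lceil\log^2n\rceil$. Independently for each $i$, choose a walk $v_0\dots v_{2t_0}$ with probability proportional to $\mu_i(v_0)\mu'_i(v_{2t_0})\prod_tP_0(v_t,v_{t+1})$. For $t\ge t_0$ all entries of $P_0^t$ are $(1+o(1))/|U|$. So for $t\le t_0$, the laws of $v_t$ and $v_{2t_0-t}$ are entrywise at most $2(P_0^T)^t\mu_i$ and $2P_0^t\mu_i'$. By~\eqref{eq:load}, for every $i$,
\[
\sum_{j\ne i}\Pr(\text{walks $i$ and $j$ meet})\le16\sum_{t,t'\le t_0}\phi(t+t')=O(d^{-1/2}\log d)(1+t_0^2\ell\nu^\ell)=o(1).
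\]
By Lemma~\ref{lem:lll}(i) with $\kappa=1/2$, the walks can be chosen pairwise disjoint. Shorten each to a path with the same ends, and attach $a_i$ and $a_i'$.
\end{proof}

\subsection{Building the frame}
A \emph{frame} is a subdigraph $\cF$ of $G$ on a set of free vertices, with the following structure. Its vertices in each layer $V_i$ are partitioned into $N$ directed paths with one or two vertices, called \emph{units}. The sets $V_i^-$ and $V_i^+$ of first and last vertices of these units are full. All other arcs go from $V_i^+$ to $V_{i+1}^-$ for some $i<q$. For each $i<q$, they form disjoint single arcs and alternating cycles that together cover $V_i^+\cup V_{i+1}^-$. The alternating cycles are called \emph{switches}. Choosing a state of every switch partitions $V(\cF)$ into $N$ directed paths from $V_1^-$ to $V_q^+$.

\begin{lemma}\label{lem:frame}
There is a frame $\cF$ with the following properties.
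\begin{itemize}
\item[(F1)] Switches occur only for $i\in\{2,4,\dots,2h\}$, and their vertices are one-vertex units. Each switch is $\ell^5$-spread and has at most $k_0:=3K2^{\ell^2}$ tails.
\item[(F2)] At most $\eta N$ directed paths of $\cF$ from $V_1^-$ to $V_q^+$ contain no switch arc.
\item[(F3)] Each switch has a distinguished head, its \emph{root}; the arc of $\cF$ leaving it is a \emph{root arc}. Suppose that the vertices of $\cF$ and of the segments can be partitioned into directed cycles of $G$ which use all the root arcs, each cycle using at least one. Then $G$ is Hamiltonian.
\end{itemize}
\end{lemma}
\begin{proof}
By (C), (S1) and (S2), the number of free vertices in a layer exceeds $N$ by between $\gamma n/(2q)$ and $6\gamma n/q$. Reserve one cell in each layer. By (G) and Lemma~\ref{lem:good}(b), its free vertices can be partitioned into directed cycles, so they span at least $n/(4qs^2)\ge6\gamma n/q$ disjoint arcs. Taking the right number of these arcs as two-vertex units, and all other free vertices as one-vertex units, gives exactly $N$ units. Do this in every layer except $V_{q-1}$. All cells chosen below are unreserved.

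\emph{The switches.} Join $V_1^+$ to $V_2^-$ by a perfect matching, using (G). For $i=2,4,\dots,2h$ in turn, do the following. Call a vertex of $V_i^+$ \emph{plain} if it is reached from $V_1^-$ without a switch arc. If more than $\eta N$ vertices are plain, some cell $W_0\subseteq V_i$ contains at least $\eta|W_0|/2$ of them. In that case choose $W_1\subseteq V_i$ and $W_2\subseteq V_{i+1}$, and take $H$ from Lemma~\ref{lem:cycles}. Apply that lemma repeatedly with $k=2^{\ell^2}$, with $Z$ the set of unused plain vertices of $W_0$, and with $F$ the set of vertices within distance $3\ell$ of the roots chosen so far. Make each resulting alternating cycle a switch, and any one of its heads the root. Stop when $|Z|<\eta|W_0|/10$. The switches are disjoint because the tracks are internally disjoint. There are at most $n2^{-\ell^2}$ switches in total, so $|F|\le n/\log n$ throughout.

Whether or not switches were added, use (G) to match the rest of $V_i^+$ to the rest of $V_{i+1}^-$, and $V_{i+1}^+$ to $V_{i+2}^-$. A round with switches lowers the number of plain vertices by at least $\eta N/(3s^2)$, and $h\ge3s^2/\eta$. So (F1) and (F2) will hold. Let $a_1a_1',\dots,a_ra_r'$ be the root arcs.

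\emph{The router.} In $V_{q-1}$ choose disjoint sets $W_0,W_1,W_2$ as before, and one more cell, whose free vertices form a set $U$. Apply Lemma~\ref{lem:cycles} $r-1$ times with $Z=W_0$ and $k=1$. Each time let $F$ consist of the vertices within distance $3\ell$ of a root or of a cycle found earlier in this step, so that $|F|=O(r(2d)^{3\ell}\log n)\le n/\log n$. Call the resulting alternating cycles \emph{comparators}. A ball of radius $\ell$ meets at most one comparator or root arc. So the vertices of all comparators and root arcs form an $\ell$-spread set, and Lemma~\ref{lem:connect} provides all the connections below at once.

A comparator $x_1,y_1,\dots,x_m,y_m$ has $m$ even, as each track contributes $2K$ tails. Connect $y_j$ to $x_{j-2}$ for $3\le j\le m$. With the state $\{x_jy_j\}$ this gives two \emph{strands}, from $x_m$ to $y_2$ and from $x_{m-1}$ to $y_1$. With the other state, the same vertices are covered by two paths from $x_m$ to $y_1$ and from $x_{m-1}$ to $y_2$. So if the strands lie on different cycles, changing the state merges these cycles. With further connections, build for each $i\le r$ a directed path $R_i$ from $a_i$ to $a_i'$ through the second strand of comparator $i-1$ and the first strand of comparator $i$, where these exist.

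The inner vertices of the paths $R_i$ lie in $2s+2$ cells of $V_{q-1}$, and there are $O(r\log^3n)\le\gamma n/(2q)$ of them. Partition the other free vertices of $V_{q-1}$ into $N$ units as above, and complete $\cF$ by perfect matchings, using (G).

Given cycles as in (F3), replace each root arc $a_ia_i'$ by $R_i$. The cycles now partition $V$, and each contains some $R_i$. For $i=1,\dots,r-1$ in turn, change the state of comparator $i$ if its strands currently lie on different cycles. Each change merges two cycles. At the end the vertices of all the $R_i$ lie on one cycle, which is therefore Hamiltonian.
\end{proof}

\subsection{Closing the frame}
Let $\cF^-$ be $\cF$ without its root arcs, and call the vertices of $V_1^-\cup V_q^+$ \emph{ports}. Two vertices are \emph{near} each other if $\cF^-$, with directions ignored, joins them by a path with at most $3h$ switch arcs. Deleting the switch arcs splits $\cF^-$ into directed paths, each with at most $2q$ vertices, two ports and four incident switch arcs. So every vertex is near at most $B:=4^{3h+1}$ ports. It is near $O(1)$ vertices in all, and these are at distance $O(1)$ from it.

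Two distinct ports are \emph{linked} if they are near each other. The link is \emph{plain} if no switch arc is needed to join them. Two distinct ports are \emph{related} if they are linked, or if some switch has a vertex near the first and a vertex near the second.

A \emph{bridge} is a directed path made of an arc from $V_q^+$ to $S_0$, a segment, and an arc from $S_1$ to $V_1^-$. A \emph{chain} of length $j\ge1$ is a sequence of $j$ disjoint bridges, each traversed forwards or backwards, in which the last port of each bridge is linked to the first port of the next. It is \emph{forbidden} if its first and last ports are related and at most $2\ell^3$ of its $j-1$ links are not plain.

\begin{lemma}\label{lem:bridges}
There is a set of $N$ disjoint bridges that contains no forbidden chain.
\end{lemma}
\begin{proof}
Keep each arc from $V_q^+$ to $S_0$, and each arc from $S_1$ to $V_1^-$, independently with probability $Cq/d$. We need both random bipartite graphs to have perfect matchings, while no forbidden chain has all its arcs kept. We apply Lemma~\ref{lem:lll}(ii) with $\kappa=1/2$ and ground set $V_q^+\cup S_0\cup S_1\cup V_1^-$. In each event below, an arc required to be kept has both ends in the support, and an arc required to be absent has an end in the support. So condition (ii) holds. Fix a vertex $v$ of the ground set.

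\emph{Obstacles to a matching.} Suppose that one of the two graphs has no perfect matching. Take a smallest set $X$, in either part, that violates Hall's condition, and let $Y$ be its neighbourhood. By minimality, $|Y|=|X|-1$, $|X|\le(N+1)/2$, and $X\cup Y$ is connected. So for each tree with classes $X,Y$ of such sizes, we forbid the event that the tree is kept and all arcs joining $X$ to vertices outside $Y$ are absent. Its support is $X\cup Y$. By (G), Lemma~\ref{lem:good}(a) and (E1), these events contribute at most
\[
\sum_{t\ge1}(2eC)^{t-1}e^{-C\eps t/20}e^t\le1/4
\]
to the sum at $v$, where $t=|X|+|Y|$.

\emph{Chains.} For a forbidden chain of length $j$, we forbid the event that its $2j$ random arcs are kept. Its support consists of their $4j$ ends. Let $Q=q^2(P\Sigma P)[V_q^+,V_1^-]$ and $\widehat Q=C^2\left(\begin{smallmatrix}0&Q\\Q^T&0\end{smallmatrix}\right)$. An entry of $\widehat Q$ is the total probability of the bridges between two ports. The entries are $O(1/d)$, and the row sums are at most $2C^2$. By (S1) and (S3), $\|Q-J\|\le\nu:=(1-\eps)^L+10\gamma$. So (E2) gives
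\begin{equation}\label{eq:Qhat}
\|\widehat Qf\|\le C^2\big(\nu\|f\|+\|f\|_1/\sqrt N\big).
\end{equation}

Let $\Lambda=\Lambda_0+\Lambda_1$ be the adjacency matrix of the links, where $\Lambda_0$ holds the plain ones. For ports $u,u'$, consider the sequences (link, bridge, \dots, link, bridge) from $u$ to $u'$ with $i$ bridges and at most $2\ell^3$ non-plain links. Weight each sequence by the product of the probabilities of its bridges, and let $f^u_i(u')$ be the total weight. Thus $f_0^u=\one_u$. We bound $\|f_i^u\|$ in two ways.

First, $f_i^u\le(\widehat Q\Lambda)^i\one_u$ entrywise. The vector on the right has $\ell_1$-norm at most $(2C^2B)^i$, which is $n^{o(1)}$ for $i\le\ell^4$. For $i=1$ its Euclidean norm is $O(d^{-1/2})$. Since $L$ and $q$ were chosen after $h$, we have $C^2B\nu\le e^{-6}$. Iterating~\eqref{eq:Qhat} gives
\begin{equation}\label{eq:short}
\|f_i^u\|=O(d^{-1/2})e^{-6i}\qquad(1\le i\le\ell^4).
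\end{equation}
Second, let $\theta=\eta/B$. Then $f_i^u\le\theta^{-2\ell^3}\big(\widehat Q(\Lambda_0+\theta\Lambda_1)\big)^i\one_u$ entrywise. By (F2), $\Lambda_0$ is a matching on at most $2\eta N$ ports. So~\eqref{eq:Qhat} gives $\|\widehat Q(\Lambda_0+\theta\Lambda_1)\|\le C^2(\nu+\sqrt{2\eta}+2\eta)\le e^{-6}$, and
\begin{equation}\label{eq:long}
\|f_i^u\|\le\theta^{-2\ell^3}e^{-6i}\qquad(i\ge0).
\end{equation}

Let $\Gamma_j$ be the $0/1$ matrix of the pairs of related ports that are the ends of some chain of length $j$. Such ports are at distance $O(j)$. By (F1), the row and column sums of $\Gamma_j$ are $O(j\log d)$ for $j\le\ell^4$, and $O(k_0)$ for every $j$.

The bridges through $v$ have total probability at most $2C^2$. Once the random arc at $v$ is chosen, only $O(\log d)$ choices of the other arc give a forbidden chain of length $1$. So these chains contribute $O(d^{-1}\log d)$. For length $j\ge2$, fix the bridge through $v$, traversed from $u$ to $u'$ say, and the number $i$ of bridges before it. The choices for the rest of the chain have total weight at most $(f_i^u)^T\Gamma_jf^{u'}_{j-1-i}$. By~\eqref{eq:short} and~\eqref{eq:long}, and including the factor $e^{4j}$ from Lemma~\ref{lem:lll}, these chains contribute at most
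\[
\sum_{2\le j\le\ell^4}O(j^2d^{-1/2}\log d)e^{-2j}+\sum_{j>\ell^4}O(jk_0)\theta^{-4\ell^3}e^{-2j}=o(1).
\]
The whole sum at $v$ is thus at most $1/2$, as required.
\end{proof}

\subsection{Choosing the states}
Let $\cD$ be the union of $\cF^-$ and the bridges from Lemma~\ref{lem:bridges}. Every vertex of a bridge has in- and out-degree $1$ in $\cD$. From now on, heads and tails are those of switches. From each head that is not a root, a unique path of non-switch arcs of $\cD$ leads to a tail, and these paths are disjoint. A \emph{step} is a switch arc followed by such a path.

Index a matrix $R$ by the tails, with $R(z,z')=1/2$ if there is a step from $z$ to $z'$, and $0$ otherwise. Its row and column sums are at most $1$. A switch with $m$ tails becomes a path on $2m-1$ vertices when its root is deleted, and the biadjacency matrix of this path has norm $2\cos(\pi/2m)$. Up to reordering and zero columns, $2R$ is the direct sum of these matrices. Hence
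\begin{equation}\label{eq:R}
\|R\|\le\cos(\pi/2k_0)\le1-k_0^{-2}.
\end{equation}

A \emph{return} of length $j\ge1$ is a sequence of steps through tails $z_0,\dots,z_j$, where $z_0,\dots,z_{j-1}$ lie in distinct switches and $z_j$ lies in the switch of $z_0$. Put $t=\ell^3$.

\begin{claim}\label{cl:return}
Every directed cycle of $\cD$ contains a return, and every return has length greater than $2t$.
\end{claim}
\begin{proof}
A directed cycle uses a bridge, since $\cF^-$ is acyclic. If it had no switch arc, its bridges would form a forbidden chain with only plain links. So the cycle consists of steps, and a shortest run of steps with both ends in one switch is a return.

A return of length $j$ is a directed path or cycle. It leaves the layer of $z_0$ and comes back to it, so it uses a bridge. A directed path in $\cF^-$ has at most $h$ switch arcs. Hence the bridges of the return form a chain with at most $j$ non-plain links, whose first and last ports are near $z_0$ and $z_j$ respectively. This chain would be forbidden if $j\le2t$.
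\end{proof}

\begin{claim}\label{cl:entropy}
Every entry of $R^t$ is at most $2^{-t/h}$.
\end{claim}
\begin{proof}
Let $W,W'$ be walks of $t$ steps from $z$ to $z'$. By Claim~\ref{cl:return}, both are paths. We show that they use the same bridges in the same order.

Suppose that $W$ uses a bridge that $W'$ does not, so that $W'$ avoids all its vertices. Take the last vertex of $W$ before this bridge, and the first after it, that lie on $W'$. The parts of $W$ and $W'$ between these two vertices form a cycle, with directions ignored, that changes direction at most twice. It contains in full every bridge it meets. Each stretch between consecutive bridges consists of at most three directed paths of $\cF^-$, so it has at most $3h$ switch arcs. Hence the bridges of the cycle form a chain whose first and last ports are linked, with at most $2t$ non-plain links. This chain is forbidden, a contradiction. If two bridges appeared in opposite orders on $W$ and $W'$, we would get a closed directed walk with at most $2t$ switch arcs, contrary to Claim~\ref{cl:return}.

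So the bridges cut all these walks into pieces in $\cF^-$ with the same sequence of ends. Give a path with $i$ switch arcs the weight $2^{-i}$. The total weight of the directed paths of $\cF^-$ from $x$ to $y$ is the probability that the random walk along reversed arcs from $y$ visits $x$, so it is at most $1$. If one of these paths has a switch arc, then all of them contain the same first tail and one of its two out-neighbours. The reversed walk visits at most one of those two heads, and moves on to that tail with probability $1/2$. So in this case the total weight is at most $1/2$. At least $t/h$ pieces of $W$ contain a switch arc, and multiplying over the pieces proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:digraph}]
Choose the states of the switches independently and uniformly. For each return, forbid the event that all its switch arcs belong to the chosen states. For length $j$, this event has probability $2^{-j}$ and its support consists of $j$ switches.

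Let $\Gamma$ be the $0/1$ matrix recording whether two tails lie in the same switch, so $\|\Gamma\|\le k_0$. Fix $j>2t$, a position $0\le i<j$ and a tail $z$. The returns of length $j$ with $z_i=z$ have total probability at most $(R^i\one_z)^T\,\Gamma\,(R^T)^{j-i}\one_z$. One of $i$ and $j-i$ is at least $t$. By Claim~\ref{cl:entropy}, both $R^t\one_z$ and $(R^T)^t\one_z$ have norm at most $2^{-t/(2h)}$. Using~\eqref{eq:R} for the other $j-t\ge j/2$ factors, the total probability is at most $k_02^{-t/(2h)}e^{-j/(2k_0^2)}$.

Take $\kappa=1/(8k_0^2)$. By Claim~\ref{cl:return} there are no shorter returns, so the sum in Lemma~\ref{lem:lll} at any switch is at most
\[
k_0^2\,2^{-t/(2h)}\sum_{j\ge1}je^{-j/(4k_0^2)}=O(k_0^6)\,2^{-\ell^3/(2h)}\le\kappa,
\]
since $k_0=O(2^{\ell^2})$. Hence some choice of states contains no return. With these states, $\cF$ and the bridges form disjoint directed cycles that cover $V(\cF)$ and the segments and use every root arc. A cycle without a root arc would lie in $\cD$, and would contain a return by Claim~\ref{cl:return}. So every cycle has a root arc, and $G$ is Hamiltonian by (F3).
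\end{proof}

\section{$k$ edge-disjoint Hamilton cycles}\label{sec:k}
\begin{proof}[Proof of Theorem~\ref{thm:k}]
Use the notation of Section~\ref{sec:hitting}, assume (P1)--(P4), and put $c=\zeta/12$. If $1\le k\le c\min\{d,\log n\}$, then $2k\le\zeta\bar d/2$, and (P1) gives $G_p\subseteq G_{\tau_{2k}}\subseteq G_{p'}$. After fewer than $k$ edge-disjoint Hamilton cycles are removed from $G_{\tau_{2k}}$, the remaining graph still satisfies the hypotheses of Lemma~\ref{lem:sandwich}. So we can remove $k$ of them in turn, and $\tau_{k\HC}\le\tau_{2k}$. The reverse inequality is trivial.
\end{proof}

\section{Deducing the sharp threshold}\label{sec:threshold}
\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
In the coupling by edge labels, every $G_p$ occurs in the process. So by Theorem~\ref{thm:main}, $G_p$ is Hamiltonian with probability $\Pr(\delta(G_p)\ge2)-o(1)$. The expected number of vertices of degree at most $1$ is $\mu$. If $\mu\to0$, then whp there are none. If $\mu\to\infty$, then whp there is one; this is proved for every $d$-regular graph in~\cite[Proposition 3.3]{CCIW}. Finally, if $d=\omega(\log n)$ and $p=x\log n/d$ for a constant $x>0$, then $\mu=n^{1-x+o(1)}$.
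\end{proof}

\section{Concluding remarks}\label{sec:remarks}
First, Theorem~\ref{thm:robust} also covers bipartite graphs. Let $G$ be bipartite and $d$-regular, with $d\ge d_0(\eps)$ and second largest eigenvalue $\lambda_2\le(1-\eps)d$. Index its biadjacency matrix $A$ so that the diagonal is a perfect matching. The directed Hamilton cycle obtained from $P=A/d$, together with this matching, is a Hamilton cycle of $G$. Graphs that are close to bipartite, but not bipartite, are not covered.

\begin{question}
Does Theorem~\ref{thm:main} hold under the one-sided assumption $\lambda_2\le(1-\eps)d$?
\end{question}

Second, our $d_0(\eps)$ is very large. The results of~\cite{BJ,Muy} depend polynomially on $1/\eps$, and so they apply to graphs with rapidly shrinking gap that ours do not reach.

\begin{question}
Can $d_0$ in Theorem~\ref{thm:main} be taken polynomial in $1/\eps$?
\end{question}

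Third, Theorem~\ref{thm:k} weakens the spectral hypothesis of~\cite{CCIW} but keeps the same order of $k$. It does not answer their question of whether $\tau_{2k}=\tau_{k\HC}$ whp for all $k\le d/2$.

\end{document}
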